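# Continuity and discontinuity of Lyapunov exponents for fiber-bunched cocycles in arbitrary dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every dimension, all Lyapunov exponents of a fiber-bunched Hölder cocycle over a one-sided subshift of finite type depend continuously on the cocycle and on the Gibbs measure. Simple exponents are pointwise Hölder continuous. No irreducibility is assumed. Over two-sided shifts the same conclusions hold under a stronger bunching inequality, and some strengthening is necessary: in every dimension $d\ge5$ we construct a fiber-bunched cocycle at which the top exponent is discontinuous in the Hölder norm.

## 1. Introduction

### 1.1 Previous results

For products of independent random matrices, continuity of the top exponent under irreducibility assumptions is due to Furstenberg–Kifer [FK] and Hennion [He], and Hölder continuity to Le Page [LP]. Without irreducibility, continuity was proved by Bocker–Viana [BV] in dimension two and by Avila–Eskin–Viana [AEV] in all dimensions. Pointwise Hölder continuity of a simple top exponent was proved by Tall–Viana [TV] in dimension two, by Barreto–Sánchez–Tall–Viana [BSTV] when the equator has dimension at most one, and by Barrientos [Ba] in general.

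The cocycles that arise in hyperbolic dynamics are not independent products. Beyond independence, general continuity theorems without irreducibility have, to our knowledge, been confined to dimension two. Malheiro–Viana [MV] treated Markov products. Backes–Brown–Butler [BBB] proved Viana's conjectures [Vi, Conjectures 10.12 and 10.13] that the exponents are continuous on fiber-bunched $GL_2$ cocycles, and on $GL_2$ cocycles with invariant holonomies. See also [FM, Ta].

Discontinuity can occur without fiber-bunching [BV], even arbitrarily close to the bunching threshold [Bu]. The role of fiber-bunching is described in [AEV, §1] as one of the outstanding open questions in the area.

### 1.2 New results

Let $(\Sigma,\sigma)$ be a transitive subshift of finite type, one-sided or two-sided, with metric
$$\varrho(x,y)=\theta^{\min\{|i|\,:\,x_i\ne y_i\}},\qquad 0<\theta<1.$$
Since $\theta$ is arbitrary, Lipschitz maps cover the Hölder case. For a Lipschitz map $A:\Sigma\to GL_d(\mathbb R)$, put $A^n(x)=A(\sigma^{n-1}x)\cdots A(x)$. Write $\kappa(g)=\|g\|\|g^{-1}\|$. We call $A$ **$q$-bunched** if
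$$\sup_x\kappa(A^n(x))^q\,\theta^n<1\quad\text{for some }n\ge1 .$$
The usual fiber-bunching condition is $q=1$.

Let $\mathcal M_Q$ be the set of fully supported ergodic invariant probability measures such that
$$Q^{-1}\mu[w]\,\mu[w']\le\mu[ww']\le Q\,\mu[w]\,\mu[w']$$
for all admissible words $ww'$, where $[w]$ denotes a cylinder. Every Gibbs measure of a Hölder potential lies in some $\mathcal M_Q$. So do the measures with local product structure considered in [BBB]. Let $\mathcal W$ be the Wasserstein distance, which metrizes weak convergence.

Write $\lambda_1\ge\dots\ge\lambda_d$ for the Lyapunov exponents and $L_k=\lambda_1+\dots+\lambda_k$.

**Theorem A.** *Suppose that $\Sigma$ is one-sided and $A$ is $1$-bunched, or that $\Sigma$ is two-sided and $A$ is $3$-bunched. Fix $\mu_0\in\mathcal M_Q$ and $K\ge\operatorname{Lip}A$. Let $(B,\mu)$ range over pairs with $\operatorname{Lip}B\le K$ and $\mu\in\mathcal M_Q$.*

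1. *For every $i$, $\lambda_i(B,\mu)\to\lambda_i(A,\mu_0)$ as $\|B-A\|_\infty+\mathcal W(\mu,\mu_0)\to0$.*
2. *If $\lambda_k(A,\mu_0)>\lambda_{k+1}(A,\mu_0)$, there are $C,c>0$ such that, for $(B,\mu)$ near $(A,\mu_0)$,*
$$|L_k(B,\mu)-L_k(A,\mu_0)|\le C\big(\|B-A\|_\infty+\mathcal W(\mu,\mu_0)\big)^c .$$
*In particular, every simple exponent is pointwise Hölder continuous.*

**Theorem B.** *Let $d\ge5$. On $\{0,1\}^{\mathbb Z}$, with a suitable $\theta$ and Bernoulli measure $\mu$, there are a fiber-bunched cocycle $A$ with values in $GL_d(\mathbb R)$ and cocycles $B_N\to A$ in the Lipschitz norm such that*
$$\limsup_{N\to\infty}\lambda_1(B_N,\mu)<\lambda_1(A,\mu).$$
*The cocycle $A$ is diagonal, depends only on $x_0$, has simple top exponent, and is $q$-bunched for every $q<1.1$.*

Thus the fiber-bunched theorem of [BBB] holds in every dimension over one-sided shifts, and fails in dimension at least five over two-sided shifts. Canonical holonomies vary continuously among fiber-bunched cocycles, so the holonomy version fails as well.

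In the one-sided case the exponent $q=1$ is optimal (§6.2). In the two-sided case we do not determine the optimal exponent, which lies in $[1.1,3]$. Nor do we decide whether $q=1$ suffices there for $d=3,4$.

A cocycle depending on finitely many coordinates is $3$-bunched when $\theta$ is small. Theorem A therefore covers finite-state Markov products in any dimension, with varying matrices and varying positive weights on a fixed transition graph. It also applies to smooth dynamics.

**Corollary C.** *Let $0<\alpha\le1$. Every hyperbolic automorphism of $\mathbb T^d$ has a $C^1$-neighborhood in $\mathrm{Diff}^{1+\alpha}(\mathbb T^d)$ on which all Lyapunov exponents of the SRB measure are continuous in the $C^{1+\alpha}$ topology.*

### 1.3 Method

As in [FK, AEV], the task is to show that perturbed orbits spend little time near a slowly growing invariant subspace, the equator. From [AEV] we take two ideas: induction on the dimension of subspaces, and the separation of pairs of orbits. We use none of its theorems.

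In place of couplings we use a second-moment argument (Lemma 8). We start an orbit at every time and count how many remain trapped near the equator. If two orbits cannot remain trapped together for long, then one orbit has bounded expected trapping time.

A further difficulty is that exterior powers of a fiber-bunched cocycle need not be fiber-bunched. Lemma 2 overcomes this. Along the strata of a suitable stratification, $g$ distorts distances by only $O(\kappa(g))$, in every exterior power.

## 2. Sections and their regularity

Until §5.3, $\Sigma$ is one-sided and $A$ is $1$-bunched. Fix $k$. The group $G=GL_d(\mathbb R)$ acts on $W=\wedge^k\mathbb R^d$, and $L_k$ is the top exponent of this action. The distortion $\kappa$ always refers to $\mathbb R^d$.

We assume that $\varepsilon=\|B-A\|_\infty$ is small and that $\mu$ lies in a neighborhood of $\mu_0$, which will be shrunk finitely many times. Large constants $C$ and small constants $c$ may change from line to line. They are independent of $B$, of $\mu$, and of the sections introduced below.

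Expectations refer to $\mu$. Stopping times refer to the $\sigma$-algebras $\mathcal F_n$ generated by $x_0,\dots,x_{n-1}$. Put $\Sigma_w=\{y:wy\in\Sigma\}$. We repeatedly use the following consequence of $\mu\in\mathcal M_Q$:

> **(Q)** Conditionally on $x\in[w]$, the law of $y=\sigma^{|w|}x$ has density between $Q^{-1}$ and $Q$ with respect to $\mu|_{\Sigma_w}$.

### 2.1 Elementary estimates

Bunching is open under uniform perturbations. Hence there is $\beta<1$ with $\kappa(B^n(x))\theta^n\le C\beta^n$. For $|w|=n$ and $y,z\in\Sigma_w$, put
$$h^B_w(y,z)=B^n(wy)B^n(wz)^{-1}.$$
For some $c_0\in(0,1]$,
$$\|h^B_w(y,z)-I\|\le C\varrho(y,z),\qquad \|h^B_w(y,z)-h^A_w(y,z)\|\le C\varepsilon^{c_0}.\tag{2.1}$$
Indeed, let $h_i^B$ be the matrix associated with the last $i$ letters of $w$. Bunching gives $h^B_{i+1}=h^B_i\big(I+O(\beta^i\varrho(y,z))\big)$, which proves the first bound. The second quantity is at most $C\beta^i+C^{i+1}\varepsilon$ for every $i$. Take $i$ to be a small multiple of $\log(1/\varepsilon)$.

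**Lemma 1.**

(a) *A Lipschitz map from a nonempty closed set $Y\subset\Sigma$ to a metric space extends to $\Sigma$ with the same image and Lipschitz constant.*

(b) *Let $a$ be an $L$-Lipschitz map from $\Sigma$ to a metric space, and let $Z$ be a nonempty compact subset of that space. There is a $9L$-Lipschitz map $b:\Sigma\to Z$ with $\operatorname{dist}(a,b)\le2\operatorname{dist}(a,Z)$.*

*Proof.* (a) Send each maximal cylinder disjoint from $Y$ to one nearest point of $Y$. By the ultrametric inequality, this defines a $1$-Lipschitz retraction onto $Y$.

(b) Put $\Delta=\operatorname{dist}(a,Z)$, and set $b=a$ where $\Delta=0$. The rest of $\Sigma$ is partitioned by the cylinders of the prefix-minimal words $w$ satisfying $\min_{[w]}\Delta\ge L\theta^{|w|}$. On each of them, let $b$ be a point of $Z$ nearest to $a([w])$. Then $\operatorname{dist}(a,b)\le2\Delta$. If $x\in[w]$ and $y\notin[w]$, minimality gives
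$$\Delta(x)\le2L\theta^{|w|-1}\le2L\varrho(x,y).$$
The triangle inequality gives the constant $9L$. ∎

### 2.2 A stratification

Identify subspaces of $W$ with their orthogonal projections. A *configuration space* $X$ is a compact, $G$-invariant, semialgebraic subset of a finite product of Grassmannians of $W$. It carries the Hilbert–Schmidt distance $|p-p'|$, which is $O(d)$-invariant and satisfies $|gp-p|\le C\|g-I\|$. Define a second metric by
$$D(p,p')=\sup_{g\in G}\frac{|gp-gp'|}{\kappa(g)}.$$
It is bounded, and
$$|p-p'|\le D(p,p'),\qquad D(gp,gp')\le\kappa(g)D(p,p'),\qquad D(hp,p)\le C\|h-I\|.\tag{2.2}$$
The last inequality follows from $\|ghg^{-1}-I\|\le\kappa(g)\|h-I\|$.

**Lemma 2.** *There are closed sets $\emptyset=X_{-1}\subset X_0\subset\dots\subset X_l=X$ and $C,M\ge1$ such that, for $p\in X_i\setminus X_{i-1}$ and $p'\in X_i$,*
$$D(p,p')\le C\operatorname{dist}(p,X_{i-1})^{-M}\,|p-p'|.$$
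*Here $\operatorname{dist}(p,\emptyset)=1$.*

*Proof.* We use semialgebraic stratification and choice, and the polynomial growth of semialgebraic functions of one variable [BCR].

We also use Puiseux's theorem with parameters [Pa]. If $U$ is an open ball and $f(a,t)$ is semialgebraic on $U\times(0,1)$, then, after shrinking $U$ and for small $t$, either $f\equiv0$ or $f=t^\nu\phi(a,t^{1/m})$. Here $\nu\in\mathbb Q$, $m\in\mathbb N$, and $\phi$ is analytic and nonzero near $\overline U\times\{0\}$. In either case,
$$|\partial_af|\le C|f|.\tag{2.3}$$

Let $Z\subset X$ be nonempty, compact and semialgebraic. Consider the semialgebraic function
$$J(p)=\sup_{p'\in Z\setminus\{p\}}\frac{D(p,p')}{|p-p'|}\in[0,\infty].$$
Let $Z'\subset Z$ be the closed semialgebraic set of points near which $J$ is unbounded. We claim that $\dim Z'<\dim Z$. This is clear if $Z$ is finite.

If the claim fails, $Z'$ contains a relatively open subset of $Z$ parametrized by a smooth semialgebraic bi-Lipschitz map $p(a)$ on a ball $U$. Put
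$$J_1(a)=\sup_{g\in G}\frac{|\partial_a(gp(a))|}{\kappa(g)}.$$
If $J_1$ were bounded on a smaller ball, integration along segments and boundedness of $D$ would make $J$ bounded near a point of $Z'$. Since $J_1$ is semialgebraic, we may therefore shrink $U$ so that $J_1\equiv\infty$.

By $O(d)$-invariance and semialgebraic choice, there is $g(a,t)=h(a,t)o(a,t)$, with $h$ positive diagonal and $o$ orthogonal, both semialgebraic, such that
$$\big|\partial_{a'}\big(g(a,t)p(a')\big)\big|_{a'=a}\big|\ge\kappa(g(a,t))/t.\tag{2.4}$$
Apply (2.3) to the entries of $h$, $o$ and $P(a,t)=g(a,t)p(a)$. After shrinking, $(\partial_ah)h^{-1}$, $\partial_ao$ and $\partial_aP$ are bounded. Consequently
$$(\partial_ag)g^{-1}=(\partial_ah)h^{-1}+h(\partial_ao)o^{-1}h^{-1}=O(\kappa(g)).$$
By the chain rule, the left side of (2.4) is at most $|\partial_aP|+C\|(\partial_ag)g^{-1}\|=O(\kappa(g))$. This is impossible as $t\to0$, and the claim follows.

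By compactness, the semialgebraic function
$$t\mapsto\sup\{J(p):p\in Z,\ \operatorname{dist}(p,Z')\ge t\}$$
is finite for $t>0$. It is therefore at most $Ct^{-M}$. Start with $Z=X$ and iterate $Z\mapsto Z'$. ∎

### 2.3 Mature sections

A *section* is a Lipschitz map $a:\Sigma\to X$. Lipschitz constants refer to $|\cdot|$ unless marked with $D$. For $x=wy$ with $|w|=n$, put
$$a_n(x)=a_w(y)=B^n(x)a(x),$$
$$\zeta_n(x)=\beta^n\operatorname{Lip}_D(a|_{[w]})\in[0,\infty],\qquad \eta_n=\zeta_n+\varepsilon^{c_0}.$$
The variable $\zeta_n$ is $\mathcal F_n$-measurable, and $\zeta_{n+1}\le\beta\zeta_n$. We call $a$ *mature* at time $n$ if $\zeta_n\le1$.

By (2.2) and bunching,
$$D\big(a_w(y),h^B_w(y,z)a_w(z)\big)=D\big(B^n(wy)a(wy),B^n(wy)a(wz)\big)\le C\zeta_n\varrho(y,z).$$
With (2.1), this gives
$$\operatorname{Lip}a_w\le C(1+\zeta_n),\qquad |a_w(y)-h^A_w(y,z)a_w(z)|\le C\eta_n.\tag{2.5}$$

## 3. The equator

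Put $\lambda=L_k(A,\mu_0)$ and
$$\mathcal S(x)=\Big\{u\in W:\limsup_n\tfrac1n\log|A^n(x)u|<\lambda\Big\}.$$
This subspace satisfies $A(x)\mathcal S(x)=\mathcal S(\sigma x)$ and is proper for $\mu_0$-almost every $x$.

**Lemma 3.** *After conjugating all cocycles by a fixed Lipschitz map $\Sigma\to G$, there is a proper subspace $E\subset W$ such that:*

(a) *$A(x)E=E$ for all $x$, and $E\subset\mathcal S(x)$ for $\mu_0$-almost every $x$;*

(b) *every Lipschitz map $v:\Sigma\to W$ satisfies $\mu_0\{x:v(x)\in\mathcal S(x)\setminus E\}=0$.*

*Proof.* Here we take $B=A$. Among sections $F$ of Grassmannians of $W$ with $\mu_0\{F\subset\mathcal S\}>0$, choose one of maximal dimension, possibly zero. There is a compact set $Y$ of positive measure on which $F\subset\mathcal S$ and $F$ lies in a single stratum $X_i\setminus X_{i-1}$. By Lemma 2, $F|_Y$ is Lipschitz for $D$. By Lemma 1(a), we may assume that this holds on all of $\Sigma$. By (2.5), the maps $F_w$ are then uniformly Lipschitz.

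Martingale convergence provides words $w_n$ with
$$\mu_0([w_n]\setminus Y)\le2^{-n}\mu_0[w_n].$$
Along a subsequence, the $F_{w_n}$ have a common domain and converge uniformly to a Lipschitz map $F_\infty$. By (Q) and Borel–Cantelli, $F_\infty\subset\mathcal S$ almost everywhere on that domain. By transitivity, we can push $F_\infty$ forward to each cylinder of length one. This produces a section $E(x)$ of the maximal dimension, with $E(x)\subset\mathcal S(x)$ almost everywhere.

Property (b) holds for $E(x)$. Otherwise we could restrict $E+\mathbb Rv$ to a suitable compact set of positive measure and extend it, contradicting maximality. Apply (b) to Lipschitz fields spanning $A(x)^{-1}E(\sigma x)$. We obtain $A(x)E(x)=E(\sigma x)$ almost everywhere, and hence everywhere.

It remains to make $E$ constant. Let $x^*$ have dense forward orbit, and let $\mathcal O$ be the $G$-orbit of $E(x^*)$. Being semialgebraic and homogeneous, $\mathcal O$ is a submanifold that is open in its closure. Since $E(\Sigma)\subset\overline{\mathcal O}$, the set $E^{-1}(\mathcal O)$ is open. It is also nonempty and forward invariant, so it equals $\Sigma$.

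Using smooth local sections of $G\to\mathcal O$ on finitely many disjoint cylinders, write $E(x)=g(x)E(x^*)$ with $g$ Lipschitz. Replace each $B(x)$ by $g(\sigma x)^{-1}B(x)g(x)$. ∎

This conjugation preserves the exponents and changes our hypotheses only by constants.

Let $\pi$ be the orthogonal projection onto $E^\perp$. Let $\mathcal V$ be the family of fields
$$v(y)=\pi h^A_w(y,z)u\qquad(y\in\Sigma_w),$$
where $w$ is any word, $z\in\Sigma_w$, and $u\in E^\perp$ is a unit vector. These fields are uniformly Lipschitz, satisfy $c\le|v|\le C$, and have finitely many possible domains. Integrals involving $v$ are taken over its domain. We claim that
$$\tfrac1m\log|\pi A^m(y)v(y)|\to\lambda\quad\text{in $\mu_0$-measure, uniformly in }v\in\mathcal V.\tag{3.1}$$

The Lyapunov spectrum of a block triangular cocycle is the union of the spectra of its diagonal blocks. Hence the cocycle on $W/E$ has top exponent $\lambda$ and slow space $\mathcal S(y)/E$. In Oseledets' theorem, convergence to $\lambda$ is uniform on compact sets of vectors outside the slow space. If $v_j\to v$ uniformly with $v_j\in\mathcal V$, then $v(y)\notin\mathcal S(y)$ almost everywhere, by Lemma 3(b). Thus $m_j^{-1}\log|\pi A^{m_j}v_j|\to\lambda$ almost everywhere whenever $m_j\to\infty$. The Arzelà–Ascoli theorem now gives (3.1).

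If $E\ne0$, its top exponent is $\lambda-\gamma$ for some $\gamma>0$. Then
$$R^v_m(y):=\frac{|\pi A^m(y)v(y)|}{\|A^m(y)|_E\|}\quad\text{satisfies}\quad\tfrac1m\log R_m^v\to\gamma\tag{3.2}$$
in the same sense. The normalized logarithms in (3.1) and (3.2) are uniformly bounded. For fixed $m$ they are equicontinuous, so integral estimates that are uniform in $v$ pass from $\mu_0$ to nearby $\mu$ with arbitrarily small loss.

For a subspace $F$, put $\delta(F)=\|\pi|_F\|$. For a section $F$ of a Grassmannian and $x=wy$ with $|w|=n$, define the $\mathcal F_n$-measurable variable
$$\delta_n=\delta_n[F]=\max_{z\in\Sigma_w}\delta(F_w(z)).$$
Suppose that $\delta_n>0$. Choose $z$ and a unit vector $u^*\in F_w(z)$ with $|\pi u^*|=\delta_n$. We call
$$v=\delta_n^{-1}\pi h^A_w(\cdot,z)u^*\in\mathcal V$$
the *field of $F$ at time $n$*. It depends only on $w$.

Let $u$ be the orthogonal projection of $h^A_w(y,z)u^*$ onto $F_n(x)$. By (2.5), $|u|\le C$ and $|\pi u-\delta_nv(y)|\le C\eta_n$. Since $\|B^m-A^m\|\le C^m\varepsilon$, for every $m\ge0$ we obtain
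$$|\pi B^m(y)u|\ge\tfrac12\delta_n|\pi A^m(y)v(y)|\qquad\text{if }\eta_n\le c^{m+1}\delta_n.\tag{3.3}$$
If $E\neq0$, then every subspace $F'$ also satisfies
$$\|B^m(y)|_{F'}\|\le2\|A^m(y)|_E\|\qquad\text{if }\delta(F')+\varepsilon\le c^{m+1}.\tag{3.4}$$

Assume $E\ne0$ until the end of §4.

**Lemma 4.** *There are $N\ge1$ and $\alpha,r_0>0$ such that the following hold whenever $\delta_n>0$ and $\eta_n\le r_0\delta_n$.*

(a) *$\delta(F_n)\ge c\delta_n$ and $\delta_{n+N}\ge c\delta_n$.*

(b) *If $\delta_n\le r_0$, then $\mathbb E[\delta_{n+N}^{-\alpha}\mid\mathcal F_n]\le\frac12\delta_n^{-\alpha}$.*

*Proof.* For any $N$, part (a) follows from (3.3) once $r_0$ is small. If also $\delta_n\le r_0$, then (3.3) and (3.4) give
$$\delta_{n+N}\ge c'\delta_nR_N^v(y),$$
with $c'$ independent of $N$. Choose $t$ with $Qe^{-t\gamma}<1/4$. By (3.2) and boundedness, for large $N$,
$$Q\sup_v\int(c'R_N^v)^{-t/N}\,d\mu_0<\tfrac13.$$
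Fix such an $N$ and put $\alpha=t/N$. For $\mu$ near $\mu_0$, part (b) follows from (Q). ∎

**From now on we take $N$ as the unit of time.** Thus $\sigma,A,B,\theta,\beta$ are replaced by their $N$-th iterates or powers, letters become blocks of $N$ letters, and exponents are multiplied by $N$. The metric is unchanged. All the estimates above persist with new constants, and Lemma 4 holds with $N=1$. We do not need the iterate to be ergodic.

## 4. Escape from the equator

Let $X$ be a configuration space with Lipschitz functions $\psi,\varphi:X\to[0,1]$. For an integer $s\ge1$, an *$s$-section* is a section $a$ with
$$\operatorname{Lip}a\le e^s,\qquad\psi\circ a\ge e^{-s}.$$

We say that $(X,\psi,\varphi)$ has the **escape property** if there are $C$, a threshold $r\in(0,\frac12]$, and a neighborhood of $\mu_0$ with the following property. For every $s$, every $B$ with $\varepsilon\le e^{-Cs}$, every $s$-section $a$ and every integrable stopping time $T$, there is a stopping time $\tau\ge T$ with $\mathbb E\tau\le C(\mathbb ET+s)$ such that, almost surely,
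$$\max_{T\le n\le\tau}\varphi(a_n)\ge r.\tag{4.1}$$

**Lemma 5.** *To prove the escape property, it suffices to obtain (4.1) on the event that $a$ is mature at time $T$.*

*Proof.* We prove the property for sections with values in $X_i$, by induction on $i$. Let $a$ be such an $s$-section and put $\Delta=\operatorname{dist}(a,X_{i-1})$.

If $\Delta(x)>2e^s\theta^n$, then $\Delta\ge\Delta(x)/2$ on the cylinder of length $n$ containing $x$. In that case Lemma 2 gives $\zeta_n(x)\le C\beta^ne^s\Delta(x)^{-M}$. Therefore
$$\zeta_n(x)>1\quad\Longrightarrow\quad\Delta(x)\le Ce^{s-cn}.\tag{4.2}$$

Let $Y=\{\Delta\le c_1e^{-s}\}$, with $c_1$ small. If $Y$ is empty, as it is for $i=0$, then $a$ is mature at time $T+Cs$. We apply the hypothesis to that time.

Otherwise, apply Lemma 1(b), restrict to $Y$, and extend by Lemma 1(a). This gives an $(s+3)$-section $b$ with values in $X_{i-1}$ and $|a-b|\le2\Delta$ on $Y$. The induction hypothesis for $(b,T)$ provides a stopping time $\tau_1$ and a threshold $r'$.

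Put $T'=C_1(\tau_1+s)$, with $C_1$ a large integer. If $a$ is not mature at time $T'$, then (4.2) gives $x\in Y$ and
$$|\varphi(a_n)-\varphi(b_n)|\le C^{n+1}\Delta(x)\le r'/2\qquad(n\le\tau_1).$$
So $\varphi(a_n)\ge r'/2$ for some $n\in[T,\tau_1]$. On the complementary event, apply the hypothesis to $(a,T')$. The resulting stopping time works in both cases. ∎

We prove the following statements by downward induction on $j$.

- **$(\mathrm S_j)$:** The Grassmannian of $j$-dimensional subspaces has the escape property, with $\psi=\varphi=\delta$.
- **$(\mathrm P_j)$:** The space of triples $(F,\ell,H)$ of subspaces of dimensions $j,1,j+1$, with $F,\ell\subset H$, has the escape property, with
$$\psi=\min\{\omega,\delta(H)\},\qquad\varphi=\max\{\delta(F),\delta(\ell)\}.$$
Here $\omega$ is the distance from a unit vector of $\ell$ to $F$.

For $j=\dim E+1$, statement $(\mathrm S_j)$ is trivial because $\delta\equiv1$.

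**Lemma 6 (occupation time).** *Assume $(\mathrm S_j)$, with threshold $r_j$. Let $s$ be large, let $\varepsilon\le e^{-Cs}$, and let $F$ be a section of $j$-dimensional subspaces. Let $S\le T$ be bounded stopping times such that $\zeta_S\le e^{-2s}$ and $\delta_S\ge r_j$ on $\{S<T\}$. Then*
$$\mathbb E\,\#\{S\le n<T:\delta_n<e^{-s}\}\le Cse^{-\alpha s}\,\mathbb E(T-S).$$

*Proof.* Work on $\{S<T\}$, at times $n\ge S$. An *excursion* begins when $\delta_n$ falls below $e^{-s}$ while no excursion is in progress. It lasts up to, but not including, the next time at which $\delta_n\ge r_j$. Lemma 4 applies at all times outside excursions.

At the beginning of an excursion, Lemma 4(a) gives $\delta(F_w)\ge ce^{-s}$ on $\Sigma_w$. Also $\operatorname{Lip}F_w\le C$ by (2.5). Thus $F_w$ extends to a $2s$-section. By $(\mathrm S_j)$ and (Q), the conditional expected length of the excursion is at most $Cs$.

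Put $V_n=\delta_n^{-\alpha}$ outside excursions and $V_n=r_j^{-\alpha}$ inside them. Let $I_n$ indicate that an excursion begins at time $n$. Then
$$\mathbb E\big[V_{n+1}+(e^{\alpha s}-r_j^{-\alpha})I_{n+1}\mid\mathcal F_n\big]\le V_n+C.$$
Outside excursions, this follows from Lemma 4. Inside, it holds because $I_{n+1}=0$ and $V_{n+1}\le V_n$.

Sum over $S\le n<T$, using $V_S\le r_j^{-\alpha}$ and $\mu\{S<T\}\le\mathbb E(T-S)$. The expected number of excursions beginning by time $T$ is at most $Ce^{-\alpha s}\mathbb E(T-S)$. Multiply by the bound on their conditional expected lengths. ∎

**Lemma 7 (pairs separate).** *$(\mathrm S_{j+1})$ implies $(\mathrm P_j)$.*

*Proof.* Let $(F,\ell,H)$ be an $s$-section, and let $\Omega$ be the event that it is mature at time $T$. We will choose constants $s_1,m,r,t_0$ in this order, independently of $s$. Put $T'=T+t_0$. On $\Omega$, define
$$\tau=\inf\{n\ge T':\max(\delta_n[F],\delta_n[\ell])\ge r\},$$
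$$S=\tau\wedge\inf\{n\ge T':\delta_n[H]\ge r_{j+1}\}.$$
Off $\Omega$, set $S=\tau=T'$. By $(\mathrm S_{j+1})$, we have $\mathbb ES\le C(\mathbb ET+s)$.

Taking $t_0$ large and $\varepsilon$ small makes $\eta_n$ as small as needed on $\Omega$ for $n\ge T'$, for all three components. In particular, Lemma 4(a) gives $\varphi\ge cr$ at time $\tau$ on $\Omega$. By Lemma 5, it remains to bound $\mathbb E\tau$.

Let $\omega_n$ be the value of $\omega$ at time $n$. Then
$$\omega_0\ge e^{-s},\qquad \omega_n\le1,\qquad |\log(\omega_{n+1}/\omega_n)|\le C_2.$$
Put $y=\sigma^nx$. Since $H_n/F_n$ is one-dimensional, every $u\in H_n\setminus F_n$ satisfies
$$\frac{\omega_{n+m}}{\omega_n}=\frac{\operatorname{dist}(B^m(y)u,F_{n+m})}{\operatorname{dist}(u,F_n)\,\|B^m(y)|_{\ell_n}\|}.$$

Suppose that $S\le n$, $n+m<\tau$ and $\delta_n[H]\ge e^{-s_1}$. Take $u$ and $v$ as in (3.3) for the section $H$. If $r$ and $\eta_n$ are small in terms of $s_1$ and $m$, then
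$$\operatorname{dist}(B^mu,F_{n+m})\ge|\pi B^mu|-r|B^mu|\ge\tfrac14e^{-s_1}|\pi A^mv|.$$
In particular $u\notin F_n$. Applying (3.4) to $\ell_n$, we obtain
$$\omega_{n+m}/\omega_n\ge c_2e^{-s_1}R_m^v(y),\tag{4.3}$$
with $c_2$ independent of $s_1$ and $m$.

Define
$$\xi_n=\begin{cases}\log\big(c_2e^{-s_1}R_m^v(\sigma^nx)\big)&\text{if }\delta_n[H]\ge e^{-s_1},\\ -C_2m&\text{otherwise.}\end{cases}$$
Choose $s_1$ so that the coefficient $Cs_1e^{-\alpha s_1}$ in Lemma 6 is at most $\gamma/(2\gamma+4C_2)$. Then use (3.2) and (Q) to choose $m$ so that $\mathbb E[\xi_n\mid\mathcal F_n]\ge\gamma m/2$ in the first case.

Let $\bar S=S\wedge L$ and $\bar\tau=\tau\wedge L$ for an integer $L$. Lemma 6, applied to $H$, gives
$$\mathbb E\sum_{\bar S\le n<\bar\tau}\xi_n\ge\frac{\gamma m}4\,\mathbb E(\bar\tau-\bar S).$$
On the other hand, $\xi_n\le\log(\omega_{n+m}/\omega_n)$ for all terms of this sum except possibly the last $m$, and those terms are bounded. Telescoping gives
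$$\sum_{\bar S\le n<\bar\tau}\xi_n\le C+\sum_{i<m}\big(\log\omega_{\bar\tau+i}-\log\omega_{\bar S+i}\big)\le C(s+\bar S).$$
Letting $L\to\infty$, we conclude that $\mathbb E\tau\le C(\mathbb ET+s)$. ∎

**Lemma 8 (second moment).** *$(\mathrm P_j)$ implies $(\mathrm S_j)$.*

*Proof.* Let $F$ be an $s$-section, and let $\Omega$ be the event that it is mature at time $T$. Let $r$ be the smaller of $r_0$ and the threshold in $(\mathrm P_j)$. Take $T'=T+Cs$ and $\varepsilon\le e^{-Cs}$, with $C$ so large that
$$\eta_n\le r_0\min(r,e^{-s}/4)\quad\text{on }\Omega\text{ for }n\ge T'.$$
Put $\tau=\inf\{n\ge T':\delta_n\ge r\}$ on $\Omega$, and $\tau=T'$ elsewhere. By Lemmas 4(a) and 5, it suffices to prove that $\mathbb E\tau\le Cb$, where $b=\mathbb ET+s$.

*Step 1: shallow times.* Call a time $i<\tau$ *deep* if $i\ge T'$ and $\delta_i\le e^{-s}/4$, and *shallow* otherwise. Both events belong to $\mathcal F_i$. The process
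$$\log\max(\delta_i,e^{-s}/4)\in[-s-2,0]$$
cannot decrease at a deep time. At a shallow time $i\ge T'$, its conditional expected increment is at least $\alpha^{-1}\log2$, by Lemma 4(b) and Jensen's inequality. Hence
$$\mathbb E\,\#\{\text{shallow times}\}\le\mathbb ET'+Cs\le Cb.\tag{4.4}$$

*Step 2: a deep orbit and a new orbit.* There is a line section $\ell\subset F$ with $\delta(\ell)\ge e^{-s}/2$ and $\operatorname{Lip}\ell\le Ce^{2s}$. To construct it, take the least $n$ with $\theta^n\le ce^{-2s}$. In each cylinder of length $n$, choose a point $z$ and a unit vector $u\in F(z)$ with $|\pi u|\ge e^{-s}$. Project $u$ onto $F(x)$ throughout that cylinder.

Suppose that $|w|=i$ and that time $i$ is deep on $[w]$. Then $\operatorname{Lip}F_w\le C$ and $\delta(F_w)\le e^{-s}/4$. On $\Sigma_w$, the triple $(F_w,\ell,F_w+\ell)$ therefore has $\psi\ge e^{-s}/4$ and Lipschitz constant at most $Ce^{3s}$. Extend it to $\Sigma$ and apply $(\mathrm P_j)$ with the stopping time $T'$.

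We obtain $\tau^*$ with $\mathbb E\tau^*\le Cb$ such that, for almost every $y\in\Sigma_w$, some $n\in[T'(y),\tau^*(y)]$ satisfies
$$\delta(F_{i+n}(wy))\ge r\qquad\text{or}\qquad\delta(F_n(y))\ge r.$$
The first alternative gives $\tau(wy)\le i+n$, and the second gives $\tau(y)\le n$. By (Q),
$$\mathbb E\big[\min\{\tau-i,\ \tau\circ\sigma^i\}\mid\mathcal F_i\big]\le Cb\qquad\text{when $i$ is deep}.\tag{4.5}$$

*Step 3: counting.* Fix an integer $L\ge1$. Put $t=\mathbb E(\tau\wedge L)$ and
$$\mathcal N(x)=\#\{0\le i<L:\tau(\sigma^ix)>L-1-i\}.$$
Invariance of $\mu$ gives $\mathbb E\mathcal N=t$ and
$$\mathbb E\mathcal N^2\le t+2\sum_{i=1}^{L-1}\mathbb E\,\#\{0\le n<L:\tau>i+n,\ \tau\circ\sigma^i>n\}.$$
Condition the $i$-th summand on $\mathcal F_i$. There are three cases.

- If $\tau\le i$, it vanishes.
- If $i$ is shallow, it is at most $Qt$, by (Q).
- If $i$ is deep, it is at most $Cb$, by (4.5).

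The expected number of deep times below $L$ is at most $t$. Using (4.4), we obtain
$$t^2\le\mathbb E\mathcal N^2\le t+2(Cb)(Qt)+2t(Cb).$$
Thus $t\le Cb$, uniformly in $L$. ∎

Lemmas 7 and 8 prove $(\mathrm S_1)$.

## 5. Proof of Theorem A

In §§5.1–5.2, operator norms refer to the action on $W$. By Oseledets' and Fubini's theorems, for each $(B,\mu)$ there is a unit vector $u_0\in W$ with $|\pi u_0|\ge1/2$ and
$$\tfrac1n\mathbb E\log|B^nu_0|\to L_k(B,\mu).$$
The constant section $\mathbb Ru_0$ has $\zeta_n\equiv0$. Lemma 6 gives, for large $s$ and $\varepsilon\le e^{-Cs}$,
$$\frac1n\sum_{i<n}\mu\{\delta_i<e^{-s}\}\le Cse^{-\alpha s}\qquad\text{for all }n\ge1.\tag{5.1}$$
If $E=0$, this is trivially true with $\alpha=1$, since $\delta_i\equiv1$.

Put $u_i=B^i(x)u_0/|B^i(x)u_0|$ and $y=\sigma^ix$. If $\delta_i\ge e^{-s}$ and $\varepsilon\le e^{-C(s+m)}$, then (3.3) gives
$$\min\{|B^m(y)u_i|,\ |A^m(y)u_i|\}\ge ce^{-s}|\pi A^m(y)v(y)|,\tag{5.2}$$
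where $v$ is the field of the section at time $i$.

### 5.1 Continuity

The function
$$L_k(B,\mu)=\inf_n\frac1n\int\log\|B^n\|\,d\mu$$
is upper semicontinuous. For the lower bound, use
$$\sum_{i<n}\log|B^m(\sigma^ix)u_i|=m\log|B^n(x)u_0|+O(m^2).$$
Together with (5.1), (5.2) and (Q), this yields
$$L_k(B,\mu)\ge\lambda-Q\sup_v\int\Big(\lambda-\tfrac1m\log|\pi A^mv|\Big)_+d\mu-\frac{s+C}m-Cse^{-\alpha s}.$$
Let $(B,\mu)\to(A,\mu_0)$, then $m\to\infty$ using (3.1), and finally $s\to\infty$. This proves continuity of every $L_k$, and hence of every $\lambda_i$.

### 5.2 The Hölder estimate

Assume that $\lambda_k(A,\mu_0)>\lambda_{k+1}(A,\mu_0)$, so that $\lambda$ is a simple exponent on $W$. For $v\in\mathcal V$, put
$$Z^v_m=\frac{\|\wedge^2A^m\|\,|v|^2}{|\pi A^mv|^2},$$
where the norm in the numerator is taken on $\wedge^2W$. By (3.1), $m^{-1}\log Z_m^v$ converges in $\mu_0$-measure to a negative constant, uniformly in $v$.

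Let $[w]$ be a cylinder of length $n$ in the domain of $v$. By the definition of $h^A$, the field $y\mapsto\pi A^n(wy)v(wy)$ is a constant multiple of some $v'\in\mathcal V$. Hence
$$Z^v_{n+m}(wy)\le Z^v_n(wy)\,Z^{v'}_m(y).$$
By (2.1), $Z_n^v$ varies by a bounded factor on $[w]$. Thus, for $0<\nu\le1$, the numbers $z_m=\sup_v\int(Z^v_m)^\nu\,d\mu$ satisfy
$$z_{n+m}\le C_3z_nz_m,$$
with $C_3$ independent of $\nu$. As in Lemma 4, take $\nu=t/m_0$, with first $t$ and then $m_0$ large. Then $C_3z_{m_0}\le1/2$ for all $\mu$ near $\mu_0$. Therefore
$$z_m\le Ce^{-c_3m}.\tag{5.3}$$

Let $M\in GL(W)$ have second singular value $s_2$ and top left singular unit vector $\xi$. For a unit vector $u$ and $g$ in a fixed compact subset of $GL(W)$, both
$$\log\frac{|gMu|}{|Mu|}\qquad\text{and}\qquad\log\frac{\|gM\|}{\|M\|}$$
are within $C\min(1,s_2/|Mu|)$ of $\log|g\xi|$. Moreover, $s_2/|Mu|\le\|\wedge^2M\|/|Mu|^2$.

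Put $\Gamma_m=\log(\|A^{m+1}\|/\|A^m\|)$. Under the hypotheses of (5.2), it follows that
$$\left|\log\frac{|B^{m+1}(y)u_i|}{|B^m(y)u_i|}-\Gamma_m(y)\right|\le C^{m+1}\varepsilon+Ce^{2s}Z^v_m(y)^\nu.$$
The left side is always bounded by a constant. Choose $s=\lceil c_3m/4\rceil$, take expectations, and average over $i$. By (5.1), (5.3) and (Q),
$$\Big|L_k(B,\mu)-\int\Gamma_m\,d\mu\Big|\le Ce^{-cm}\qquad\text{if }\varepsilon\le e^{-Cm}.$$
This applies to $(A,\mu_0)$ as well. Since $\operatorname{Lip}\Gamma_m\le C^{m+1}$,
$$|L_k(B,\mu)-L_k(A,\mu_0)|\le Ce^{-cm}+C^{m+1}\mathcal W(\mu,\mu_0).$$
Take $m$ to be a small multiple of $-\log(\varepsilon+\mathcal W(\mu,\mu_0))$. This completes the one-sided case.

### 5.3 Two-sided shifts

We use the standard reduction along stable holonomies, keeping track of its loss of regularity. A similar strong bunching hypothesis appears in [BG].

If $A$ is $3$-bunched, there is $a\ge1$ with $a^3\theta<1$ and $\kappa(B^n)\le Ca^n$ for all $B$ near $A$. Fix an admissible past for each letter. Let $\bar x$ be obtained from $x$ by replacing its past with the one assigned to $x_0$. Put
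$$\Phi_n(x)=B^n(\bar x)^{-1}B^n(x).$$
Then $\Phi_{n+1}=\Phi_n\big(I+O((a\theta)^n)\big)$. So $\Phi_n$ converges, with error $O((a\theta)^n)$, to a map $\Phi_B$ that is uniformly bounded together with its inverse. As in (2.1), $\|\Phi_B-\Phi_A\|_\infty\le C\varepsilon^c$.

If $x_i=y_i$ for $|i|<2n$, telescoping gives
$$B^n(y)^{-1}B^n(x)=I+O\Big(\sum_{i<n}a^i\theta^{2n-i}\Big)=I+O((a\theta)^n).$$
The same holds for $\bar x,\bar y$. Therefore $\Phi_B$ is uniformly Lipschitz for the metric with parameter $\theta'=\sqrt{a\theta}$.

The cocycle
$$B^+(x)=\Phi_B(\sigma x)B(x)\Phi_B(x)^{-1}=\lim_nB^n(\overline{\sigma x})^{-1}B^{n+1}(\bar x)$$
depends only on $(x_i)_{i\ge0}$ and has the same exponents as $B$. It is uniformly Lipschitz for $\theta'$. It is $1$-bunched for that metric, because $a\theta'=\sqrt{a^3\theta}<1$.

Finally, $\|B^+-A^+\|_\infty\le C\varepsilon^c$. By Jensen's inequality, the new Wasserstein distance between the projected measures is at most $\mathcal W(\mu,\mu_0)^c$. The one-sided theorem applies. ∎

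### 5.4 Proof of Corollary C

Split $\mathbb R^d=\bigoplus E_i$ according to the moduli of the eigenvalues of the automorphism $f_0$. For $f$ that is $C^1$-close to $f_0$, this continues to a dominated splitting $\bigoplus E_i^f$, and $f$ is conjugate to $f_0$.

By standard hyperbolic theory, the splitting and the conjugacy vary continuously with $f$ in the uniform topology. They are Hölder, with an exponent that is uniform on a $C^1$-neighborhood and constants that are locally bounded in $C^{1+\alpha}$.

Code $f_0$ by a Markov partition, and identify $E_i^f$ with $E_i$ by projection. For one fixed $\theta$, the restrictions $Df|_{E_i^f}$ become Lipschitz cocycles. They depend continuously on $f$ in the uniform norm and have locally bounded Lipschitz constants. Since $\kappa(f_0^n|_{E_i})$ grows at most polynomially, they are $3$-bunched on a smaller $C^1$-neighborhood.

The SRB measure corresponds to the Gibbs measure of $-\log|\det Df|_{E^u}|$ [Bo]. It varies weakly continuously, and locally it lies in a fixed $\mathcal M_Q$. Apply Theorem A to each $E_i^f$. ∎

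## 6. Discontinuity

### 6.1 Proof of Theorem B

Let $\Sigma=\{0,1\}^{\mathbb Z}$ and $\theta=2^{-1.1}$. Let $\mu$ be the Bernoulli measure with $\mu\{x_0=1\}=10^{-3}$. Put
$$a(1)=b(1)=2,\qquad a(0)=\tfrac12,\qquad b(0)=2^{-0.02}.$$
In the basis $e_0,\dots,e_4$, define
$$A(x)=\operatorname{diag}\big(1,a(x_0),b(x_0),a(x_0),b(x_0)\big).$$
Since $\kappa(A(x))=2$, this cocycle is $q$-bunched for all $q<1.1$. Both $\log a$ and $\log b$ have negative mean, so $\lambda_1(A)=0$ is simple.

Across a long run of ones, the perturbation opens a route $e_0\to e_1\to e_3\to e_0$ that cancels the direct route $e_0\to e_0$. Its amplitude depends on distant symbols, and the coordinates $e_2,e_4$ compensate for that dependence. The correction for a symbol at distance $n$ is applied about halfway between that symbol and the run. Its Lipschitz cost is then about $\theta^{-n/2}$ instead of $\theta^{-n}$. This is where two-sidedness is used.

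**Step 1: isolated runs.** Let $N$ be large, let $U=\{x:x_i=1\text{ for }|i|\le N\}$, and let $\chi$ be its indicator. Let $U'\subset U$ be defined by the following condition: for every $j\ge1$, at most $j/200$ of the $j$ symbols immediately preceding the central block are ones, and the same holds for the $j$ symbols immediately following it.

By independence and the law of large numbers, $\mu(U')=\rho\,\mu(U)$, where $\rho>0$ does not depend on $N$. Put
$$L=\Big\lfloor\frac{\rho}{8\mu(U)}\Big\rfloor,\qquad U^*=\{x\in U':\sigma^ix\notin U\text{ for }0<|i|\le2L\}.$$
On $U'$ we have $x_{\pm(N+1)}=0$, so every other occurrence of the block is disjoint from the central one. Hence $\mu(U'\setminus U^*)\le4L\mu(U)^2$. Consequently $N=o(L)$ and, for large $N$,
$$L\,\mu(U^*)\ge\rho^2/32.\tag{6.1}$$

**Step 2: the perturbation.** For $n\ge1$, put
$$a_n(x)=\prod_{i=1}^{n-1}a(x_{-i}),\qquad b_n(x)=\prod_{i=1}^{n-1}b(x_{-i}),\qquad\hat a_n=\min\{a_n,\,2^{N-0.99(n-N-1)}\}.$$
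On $U'$ we have $\hat a_n=a_n$ for all $n$. Define
$$S=\sum_{n=1}^{3N}\hat a_n,\qquad p=\frac{N\chi}S,\qquad r=2^{-0.6N}.$$
On $U$ we have $S\ge2^N$. For $3N<n\le L$, put $m(n)=\lceil(n-N)/2\rceil$ and
$$g_n=-\frac{\chi\,\hat a_n}{r\,S\,b_{m(n)}},\qquad f=\sum_{n=3N+1}^Lg_n\circ\sigma^{m(n)}.$$
Let $p',f'$ be the compositions of $p,f$ with the reflection $(x_i)\mapsto(x_{-i})$. Finally, set
$$B=B_N=A+\Big(\frac{e_1}N+fe_2\Big)e_0^{\mathsf T}+e_0\Big(\frac{e_3}N+f'e_4\Big)^{\mathsf T}-\chi\,(p'e_3+re_4)(pe_1+re_2)^{\mathsf T}.$$

**Step 3: Lipschitz convergence.** A function $g$ that depends only on the coordinates $|i|\le R$ has $\operatorname{Lip}g\le2\cdot2^{1.1R}\|g\|_\infty$.

Write $n=3N+j$ with $j\ge1$. On $U$ we have $b_{m(n)}\ge2^{N-0.01j}$, so
$$\|g_n\|_\infty\le C\,2^{-2.38N-0.98j}.$$
The function $g_n\circ\sigma^{m(n)}$ depends only on the coordinates
$$|i|\le m(n)+N\le2N+(j+1)/2.$$
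Its Lipschitz norm is therefore at most $C2^{-0.18N-0.43j}$. Summing over $j$ shows that $f,f'\to0$ in the Lipschitz norm.

Next, $\|p\|_\infty\le N2^{-N}$, and $p$ depends only on the coordinates $|i|<3N$. If $x,y\in U$ and $\varrho(x,y)=\theta^i$ with $N<i<3N$, then
$$|S(x)-S(y)|\le C2^{N-0.99(i-N)},\qquad|p(x)-p(y)|\le CN2^{-N-0.99(i-N)}.$$
Using the sup bound at distances at least $\theta^N$, we obtain $\operatorname{Lip}p\le CN2^{0.32N}$. Hence $rp$, $rp'$ and $pp'$ tend to zero in the Lipschitz norm. So does $r^2\chi$, whose norm is $O(2^{-0.1N})$. Thus $B_N\to A$ in the Lipschitz norm.

**Step 4: exact cancellation.** Let $x\in U^*$, and put $B_-=B^L(\sigma^{-L}x)$ and $B_+=B^L(\sigma x)$. At the times involved in these two products, $\chi$ vanishes. Therefore $B_-e_0=e_0+Ye_1+Ze_2$, where
$$Y=\frac1N\sum_{n=1}^La_n(x),\qquad Z=\sum_{m=1}^Lf(\sigma^{-m}x)\,b_m(x).$$
Since the run is isolated, only the terms with $m(n)=m$ contribute to $f(\sigma^{-m}x)$. Thus
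$$Z=-\frac1{rS}\sum_{n=3N+1}^La_n,\qquad\text{and so}\qquad pY+rZ=1.$$
Symmetrically, $B_+^{\mathsf T}e_0=e_0+Y'e_3+Z'e_4$ with $p'Y'+rZ'=1$. It follows that
$$e_0^{\mathsf T}B_+B(x)B_-e_0=1-(p'Y'+rZ')(pY+rZ)=0.$$

Put $M_1=B(x)B_-$ and $M_2=B_+$. The vectors $M_1e_0$ and $M_2^{\mathsf T}e_0$ are orthogonal, and both have norm at least one. Let $\Pi_1,\Pi_2$ be the orthogonal projections onto the lines they span. Then
$$\|(I-\Pi_1)M_1\|\le\|\wedge^2M_1\|,\qquad\|M_2(I-\Pi_2)\|\le\|\wedge^2M_2\|.$$
Since $I=(I-\Pi_1)+(I-\Pi_2)\Pi_1$, we obtain
$$\|M_2M_1\|\le\|M_2\|\,\|\wedge^2M_1\|+\|\wedge^2M_2\|\,\|M_1\|.$$

The pair $(\|A\|,\|\wedge^2A\|)$ equals $(1,2^{-0.02})$ at a zero and $(2,4)$ at a one. Each of the two products involves at most $L/200+o(L)$ ones. As $B_N\to A$ uniformly,
$$\log_2\|M_i\|\le0.005L+o(L),\qquad\log_2\|\wedge^2M_i\|\le-0.0099L+o(L).$$
For large $N$ we conclude that
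$$\|B^{2L+1}(\sigma^{-L}x)\|\le2^{-L/250}\qquad(x\in U^*).\tag{6.2}$$

**Step 5: the exponent drops.** Fix $m$ and put $\phi=\frac1m\log^+\|B^m\|$. Averaging over the $m$ ways to cut a product into blocks of length $m$ gives
$$\log\|B^n(x)\|\le\sum_{i<n}\phi(\sigma^ix)+Cm\qquad\text{for all }n,x.\tag{6.3}$$
Along an orbit, the intervals $[i-L,i+L]$ with $\sigma^ix\in U^*$ are disjoint. Use (6.2) on these intervals and (6.3) on the gaps. Since $\phi\ge0$, the ergodic theorem gives
$$\lambda_1(B)\le\int\phi\,d\mu+\mu(U^*)\Big(Cm-\frac{L\log2}{250}\Big).$$
Let $N\to\infty$ and then $m\to\infty$. By (6.1),
$$\limsup_N\lambda_1(B_N)\le-\frac{\rho^2\log2}{8000}<0=\lambda_1(A).$$
For $d>5$, add the diagonal block $a(x_0)I_{d-5}$ to both $A$ and $B_N$. ∎

### 6.2 Optimality over one-sided shifts

The same argument gives a one-sided counterpart of Butler's examples [Bu]. Let $1/2<t<1$ and $\theta=2^{-t}$. Choose a Bernoulli measure with $0<\mu\{x_0=1\}<(1-t)/2$, and let $A=\operatorname{diag}(1,a(x_0))$. This cocycle is $q$-bunched for all $q<t$.

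In Step 1, take $U=\{x_0=\dots=x_N=1\}$ and replace $j/200$ by $(1-t)j/2$. Put
$$S=\sum_{n=1}^L\min\{a(x_1)\cdots a(x_{n-1}),\,2^{N-t(n-N-1)}\},\qquad B_N=\begin{pmatrix}1&1/N\\-N\chi/S&a(x_0)\end{pmatrix}.$$
This cocycle depends only on nonnegative coordinates. Estimating as for $p$ in Step 3 gives $\operatorname{Lip}(\chi/S)\le C2^{-(1-t)N}$, so $B_N\to A$ in the Lipschitz norm.

On $U^*$, the vectors $M_1e_0=(1,-N/S)$ and $M_2^{\mathsf T}e_0=(1,S/N)$ are orthogonal. Also
$$\log_2\|M_i\|\le(1-t)L/2+o(L),\qquad\log_2|\det M_i|\le-tL+o(L).$$
Steps 4 and 5 give $\limsup_N\lambda_1(B_N)<0=\lambda_1(A)$. Hence no $q<1$ suffices in the one-sided part of Theorem A.

## References

[AEV] A. Avila, A. Eskin, M. Viana, *Continuity of the Lyapunov exponents of random matrix products*, arXiv:2305.06009.

[Ba] P. G. Barrientos, *Pointwise Hölder continuity of Lyapunov exponents of random matrix products*, arXiv:2610.12698.

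[BBB] L. Backes, A. Brown, C. Butler, *Continuity of Lyapunov exponents for cocycles with invariant holonomies*, J. Mod. Dyn. 12 (2018).

[BCR] J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.

[BG] J. Bochi, E. Garibaldi, *Extremal norms for fiber-bunched cocycles*, J. Éc. polytech. Math. 6 (2019).

[Bo] R. Bowen, *Equilibrium States and the Ergodic Theory of Anosov Diffeomorphisms*, Lecture Notes in Math. 470, Springer, 1975.

[BSTV] A. C. Barreto, A. Sánchez, E. Y. Tall, M. Viana, *Hölder regularity of the top Lyapunov exponent for random matrix products with low-dimensional equator*, arXiv:2610.17153.

[Bu] C. Butler, *Discontinuity of Lyapunov exponents near fiber bunched cocycles*, Ergodic Theory Dynam. Systems 38 (2018).

[BV] C. Bocker-Neto, M. Viana, *Continuity of Lyapunov exponents for random two-dimensional matrices*, Ergodic Theory Dynam. Systems 37 (2017).

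[FK] H. Furstenberg, Y. Kifer, *Random matrix products and measures on projective spaces*, Israel J. Math. 46 (1983).

[FM] C. Freijo, K. Marin, *Continuity of Lyapunov exponents for non-uniformly fiber-bunched cocycles*, arXiv:1910.14102.

[He] H. Hennion, *Loi des grands nombres et perturbations pour des produits réductibles de matrices aléatoires indépendantes*, Z. Wahrsch. Verw. Gebiete 67 (1984).

[LP] É. Le Page, *Régularité du plus grand exposant caractéristique des produits de matrices aléatoires indépendantes et applications*, Ann. Inst. H. Poincaré Probab. Statist. 25 (1989).

[MV] E. Malheiro, M. Viana, *Lyapunov exponents of linear cocycles over Markov shifts*, Stoch. Dyn. 15 (2015).

[Pa] W. Pawłucki, *Le théorème de Puiseux pour une application sous-analytique*, Bull. Polish Acad. Sci. Math. 32 (1984).

[Ta] E. Y. Tall, *Log-Hölder continuity at zero Lyapunov gap for finite state Markov GL(2)-cocycles*, arXiv:2608.22157.

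[TV] E. Y. Tall, M. Viana, *Moduli of continuity for the Lyapunov exponents of random GL(2)-cocycles*, Trans. Amer. Math. Soc. 373 (2020).

[Vi] M. Viana, *Lectures on Lyapunov Exponents*, Cambridge University Press, 2014.
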